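\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor,mdframed}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{result}[theorem]{Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newmdenv[hidealllines=true,backgroundcolor=gray!15]{graybox}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chiP}{\chi'_{\mathrm P}}
\newcommand{\chif}{\chi'_{\mathrm f}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\dist}{\mathrm{dist}}

\title{Edge Painting: Kahn's Theorems Hold Online}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kahn proved two asymptotically optimal bounds for list edge coloring: lists of size $(1+o(1))\chi'$ suffice in every multigraph, and lists of size $(1+o(1))\Delta$ suffice in bounded-rank hypergraphs of small codegree. In the online version of list coloring, known as \emph{painting}, an adaptive adversary reveals the lists one color at a time, and each color must be used at once. Kahn's proofs need the complete lists in advance. For painting multigraphs, the best general bound has been the Shannon-type bound $3\Delta/2$.

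\smallskip
We show that both theorems hold online. First, every multigraph can be edge-painted with $\chi'+O(\Delta^{3/4}\log\Delta)$ colors per edge. This proves the asymptotic form of the online list edge coloring conjecture, and the polynomial error term appears to be new even for ordinary lists. Second, every bounded-rank hypergraph of codegree $o(\Delta)$ can be edge-painted with $(1+o(1))\Delta$ colors per edge. Neither bound depends on the number of vertices.
\end{abstract}

\tableofcontents

\section{Introduction}

In the edge painting problem, a multigraph $G$ of maximum degree $\Delta$ is known in advance, but the colors permitted on its edges are not. Colors arrive one by one, each with the set of uncolored edges that may receive it. The algorithm must immediately give the color to a matching inside this set, and the color is then gone. The \emph{paint index} $\chiP(G)$ is the least $k$ for which some algorithm colors every edge by the $k$-th time it is offered a color. This model is due to Schauz~\cite{Sch09} and Zhu~\cite{Zhu09}. Writing $\chif$, $\chi'$ and $\chi'_\ell$ for the fractional, ordinary and list chromatic index, we have
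\[
\Delta\le \chif(G)\le\chi'(G)\le\chi'_\ell(G)\le\chiP(G)\le 2\Delta-1,
\]
where the last bound comes from the greedy algorithm.

The offline problem is well understood asymptotically. The list edge coloring conjecture proposed that $\chi'_\ell=\chi'$, and Galvin~\cite{Gal95} proved this for bipartite multigraphs. Kahn~\cite{Kah96} proved $\chi'_\ell\le(1+o(1))\Delta$ for simple graphs, and more generally for bounded-rank hypergraphs of small codegree. Molloy and Reed~\cite{MR00} later sharpened the error term. In general multigraphs the right benchmark is $\chif$, and a second theorem of Kahn~\cite{Kah00} gives $\chi'_\ell\le(1+o(1))\chif$.

The online form of the conjecture asks whether $\chiP=\chi'$ for all multigraphs. Offline bounds do not transfer automatically: for vertex coloring, the gap between painting and list coloring is unbounded~\cite{DGK16}. What does transfer are proofs by kernels and by polynomials. Schauz~\cite{Sch09} extended Galvin's theorem to painting, as well as the bound $\lfloor 3\Delta/2\rfloor$ of Borodin, Kostochka and Woodall~\cite{BKW97}. His painting version of the Alon--Tarsi theorem~\cite{Sch10} covers the algebraic method of H\"aggkvist and Janssen~\cite{HJ97}, which gives $\Delta+O(\Delta^{2/3}\sqrt{\log\Delta})$ for simple graphs. Gutowski~\cite{Gut11} showed that fractional painting and fractional coloring agree, which treats a fixed graph whose edges are replicated many times.

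Kahn's proofs are of a different kind. They apply the Lov\'asz Local Lemma to the complete lists, and so say nothing about an adversary who chooses the next color after seeing how the previous ones were used. To our knowledge, the online versions of his theorems for multigraphs and for hypergraphs have both remained open. We prove them here.

\subsection{Our Results}

Our first result determines the paint index of every multigraph up to a lower-order term.

\begin{graybox}
\begin{result}[Painting Multigraphs; see Theorem~\ref{thm:multi}]\label{res:multi}
Every multigraph $G$ of maximum degree $\Delta\ge2$ satisfies $\chiP(G)\le\chif(G)+O(\Delta^{3/4}\log\Delta)$.
\end{result}
\end{graybox}

Our second result is the online counterpart of the hypergraph theorem of~\cite{Kah96}.

\begin{graybox}
\begin{result}[Painting Hypergraphs; see Theorem~\ref{thm:hyper}]\label{res:hyper}
Every hypergraph $G$ of bounded rank, maximum degree $\Delta$ and codegree $o(\Delta)$ satisfies $\chiP(G)\le(1+o(1))\Delta$.
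\end{result}
\end{graybox}

The leading terms in both results are optimal, even offline. Result~\ref{res:multi} also gives $\chi'_\ell\le\chi'+O(\Delta^{3/4}\log\Delta)$ for all multigraphs. The error term in~\cite{Kah00} is $o(\Delta)$, and we know of no earlier polynomial saving. We do not prove the exact equality $\chiP=\chi'$, we claim no improvement for simple graphs, and we do not consider running time.

\subsection{Technical Overview}

Our approach comes from the work of Blikstad, Svensson, Vintan and Wajc~\cite{BSVW24,BSVW25} on a different problem, in which the \emph{edges} of an unknown simple graph arrive online. They keep a probability for each edge and color, rescale it by Bayes' rule so that it is a martingale, and show in~\cite{BSVW25} that these martingales concentrate even against an adaptive adversary. (See~\cite{BMV26} for a distributed application.) Exchanging the roles of edges and colors suggests the following algorithm.

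\begin{graybox}
Fix $K$ slightly larger than $\chif(G)$, and set $z_e=1/K$ for every edge $e$.\\[2pt]
When a color is offered to a set $L$ of edges:
\begin{itemize}
\item Give it to a random matching $M\subseteq L$ with $\Pr[e\in M]=z_e$ for all $e\in L$.
\item For $e\in L$, replace $z_e$ by $0$ if $e\in M$, and by $z_e/(1-z_e)$ otherwise.
\end{itemize}
\end{graybox}

The weight of an uncolored edge runs through $1/K,1/(K-1),\dots$, so the edge is colored within $K$ offers. The algorithm is well defined as long as $z$ stays in the matching polytope. Up to a small loss, this polytope is described by local linear constraints, and the left-hand side of each is a martingale. As in~\cite{BSVW25}, we keep the steps small by capping the weights, and hand edges that reach the cap to a greedy algorithm.

A fixed constraint then fails with probability $\exp(-\Delta^{\Omega(1)})$. This suffices when $\Delta$ is at least polylogarithmic in the number $n$ of vertices, but on larger graphs some constraints will fail. For edge arrivals, such a dependence on $n$ is unavoidable~\cite{BMN92}. In painting the graph is known, and we can remove it.

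To do so we iterate a second idea of~\cite{BSVW25}. Their randomized algorithm lets some vertices go bad and treats these separately. This works because many bad vertices in one neighborhood are far less likely than a single one. In our setting, when a constraint is close to failing, we create a \emph{guard} that takes over all random choices near it, and makes them deterministically to protect the nearby constraints. A constraint can tolerate a few guards. Having too many guards nearby is a new bad event, whose failure exponent has grown by a larger factor than its radius. We protect against this event with guards of the next level, and continue until one guard can watch the whole graph. The outcome is a local lemma against adaptive adversaries (Lemma~\ref{lem:oll}).

Each guard uses the potential method of Erd\H{o}s and Selfridge~\cite{ES73}. Tracking tuples of disjoint dangerous events goes back to Beck~\cite{Bec91,Bec08}, and amplification of local lemma instances is used in distributed computing~\cite{FG17,CP19}. Pegden~\cite{Peg11} applied a different local lemma to games on sequences.

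\paragraph{Local rounding.} Guards can only control local random choices, so the matching $M$ must be sampled locally. For multigraphs, we decompose $z$ into $O(\Delta^2)$ matchings and merge them in pairs along short alternating paths, following~\cite{AFK02,CVZ11}. For hypergraphs, we use a random greedy process in the spirit of Spencer~\cite{Spe95}, truncated as in Nguyen and Onak~\cite{NO08}.

\paragraph{Paper outline.} Section~\ref{sec:prelim} contains definitions. Section~\ref{sec:paint} reduces painting to local rounding. Results~\ref{res:multi} and~\ref{res:hyper} are derived in Sections~\ref{sec:multi} and~\ref{sec:hyper}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Problem statement.} Let $G=(V,E)$ be a finite hypergraph, possibly with parallel edges, in which every edge has between $2$ and $r$ vertices and every degree is at most $\Delta\ge 1$. Multigraphs are the case $r=2$. The \emph{codegree} of $G$ is the largest number of edges containing two given vertices. A \emph{matching} is a set of pairwise disjoint edges, and we identify it with its indicator vector.

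In each round, the adversary \emph{offers} a color to a nonempty set $L$ of uncolored edges, and the algorithm colors a matching contained in $L$. An edge of $L$ that stays uncolored is \emph{refused} in this round. Thus $\chiP(G)\le k$ if and only if some deterministic algorithm refuses every edge fewer than $k$ times.

\begin{lemma}[Greedy Painting]\label{lem:greedy}
$\chiP(G)\le r(\Delta-1)+1$.
\end{lemma}
\begin{proof}
Color a maximal matching of $L$. Whenever an edge is refused, one of the at most $r(\Delta-1)$ other edges meeting it is colored.
\end{proof}

\paragraph{Notation.} Two vertices are adjacent if they lie in a common edge. A ball of integer radius $\rho$ in the resulting metric has at most $(r\Delta)^\rho$ vertices. Products of vectors are taken coordinatewise, and logarithms are natural.

\paragraph{Edge coloring multigraphs.} We use two known results. Let $e_H(U)$ be the number of edges of a multigraph $H$ inside the vertex set $U$.

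\begin{fact}[Edmonds~\cite{Edm65}]\label{fact:edmonds}
$\chif(H)$ is the maximum of $\Delta(H)$ and of the numbers $2e_H(U)/(|U|-1)$ over odd sets $U$ with $|U|\ge3$. In particular, $\chif(H)\le 3\Delta(H)/2$.
\end{fact}

\begin{fact}\label{fact:scheide}
Every multigraph $H$ satisfies $\chi'(H)\le\chif(H)+3\sqrt{\chif(H)}$.
\end{fact}

Fact~\ref{fact:scheide} is a weak form of a bound of Scheide~\cite{Sche10}. It also follows from the Goldberg--Seymour theorem~\cite{CJZ19}.

\subsection{Tests and Local Rounding}

Give every vertex an independent random \emph{seed}. A \emph{$\rho$-local random matching} is a measurable function of the seeds whose value $M$ is always a matching, and for which the event $e\in M$ depends only on the seeds of vertices within distance $\rho$ of $e$. The function itself may be designed with knowledge of all of $G$.

A \emph{test} $T$ consists of an edge set $E_T$, a capacity $c_T>0$ and a root vertex. For $x\in\mathbb{R}^E$, let
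\[
\load_T(x)=\frac1{c_T}\sum_{e\in E_T}x_e .
\]
The \emph{vertex test} of $v$ consists of the edges containing $v$, with capacity $1$ and root $v$.

\begin{definition}[Systems of Tests]\label{def:system}
Let $\rho\ge1$ be an integer and $w\ge1$. A family of tests that includes all vertex tests is a \emph{$(\delta,\rho,w)$-system} if the following hold.
\begin{itemize}
\item[(T1)] Each vertex is the root of at most $(r\Delta)^\rho$ tests, and all vertices of the edges in $E_T$ are within distance $\rho$ of the root of $T$.
\item[(T2)] $\load_T(M)\le w$ for every test $T$ and every matching $M$.
\item[(T3)] For every $x\in\mathbb{R}_{\ge0}^E$ with all loads at most $1$, there is a $\rho$-local random matching $M\subseteq\mathrm{supp}(x)$ with $\Pr[e\in M]\ge(1-\delta)x_e$ for all $e$.
\end{itemize}
\end{definition}

\section{Edge Painting (via Local Rounding)}\label{sec:paint}

In this section we show that a system of tests yields a painting algorithm.

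\begin{theorem}\label{thm:general}
Suppose $G$ has a $(\delta,\rho,w)$-system with $0<\delta\le1/6$. Let $\kappa$ satisfy $\kappa\ge|E_T|/c_T$ for every test $T$, and
\begin{equation}\label{eq:kappa}
\delta^3\kappa\ge270\,w\rho\log(r\Delta).
\end{equation}
Then $\chiP(G)\le(1+6r\delta)\kappa$.
\end{theorem}

\subsection{The Algorithm}

The random matching from the overview is replaced by a deterministic one, supplied by the following lemma. We prove it in Section~\ref{sec:drift}.

\begin{lemma}[Steady Rounding Lemma]\label{lem:steady}
Fix a $(\delta,\rho,w)$-system with $0<\delta\le1/6$. In each round $t$, an adaptive adversary presents $x^t\in\mathbb{R}_{\ge0}^E$ with all loads at most $1-2\delta$, together with coefficients $a^t\in[0,1]^E$. There is a deterministic rule that answers with a matching $M^t\subseteq\mathrm{supp}(x^t)$ so that, for every test $T$ and every $t$,
\[
\sum_{j\le t}\load_T\big(a^j(x^j-M^j)\big)\le W:=\frac{270\,w\rho\log(r\Delta)}{\delta}.
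\]
\end{lemma}

\begin{definition}[Parameters]
Let $K=\lceil(1+6\delta)\kappa\rceil$ and $s=\lceil\delta K\rceil$.
\end{definition}

Inequality~\eqref{eq:kappa} implies $\delta\kappa\ge2$ and $W\le\delta^2\kappa$. Hence
\begin{equation}\label{eq:params}
K\le(1+7\delta)\kappa,\qquad s\le3\delta\kappa<K,\qquad W\le\delta s .
\end{equation}

Each edge has a counter $\ell_e$ and a weight $z_e$. An edge becomes \emph{late} when its counter reaches $s$. From then on its weight stays at $1/s$, even after it is colored.

\begin{graybox}
\textbf{Algorithm 1: Edge Painting.}\\
Initially $\ell_e=K$ and $z_e=1/K$ for all $e$. When a color is offered to $L$:
\begin{enumerate}
\item Choose a maximal matching $M'$ among the late edges of $L$.
\item Let $A$ be the set of edges of $L$ that are not late and meet no edge of $M'$.
\item For $e\in A$ set $x_e=z_e$ and $a_e=s/(\ell_e-1)$. For $e\notin A$ set $x_e=a_e=0$.
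\item Pass $(x,a)$ to the rule of Lemma~\ref{lem:steady}, obtaining $M\subseteq A$. Color $M\cup M'$.
\item For $e\in M$ set $z_e=0$. For $e\in A\setminus M$ decrease $\ell_e$ by one and set $z_e=1/\ell_e$.
\end{enumerate}
\end{graybox}

The set $M\cup M'$ is a matching by the definition of $A$. Edges of $A$ have $\ell_e\ge s+1$, so $a\in[0,1]^E$.

\subsection{Analysis}

\paragraph{Analysis Overview.} We first show that the loads of $z$ stay below $1-2\delta$, which makes Step~4 legal. Since late edges keep their weight, the same bound shows that few edges at any vertex become late.

\begin{lemma}\label{lem:loads}
At all times, $\load_T(z)\le1-2\delta$ for every test $T$.
\end{lemma}
\begin{proof}
Initially $\load_T(z)\le\kappa/K\le1/(1+6\delta)\le1-3\delta$, as $\delta\le1/6$. Suppose the claim holds before each of the first $t$ rounds. Since $x\le z$, all calls to Lemma~\ref{lem:steady} in these rounds are legal. In one round, the weight of an edge $e\in A$ whose counter was $\ell$ changes by
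\[
\frac{1-M_e}{\ell-1}-\frac1\ell=\frac{1/\ell-M_e}{\ell-1}=\frac{a_e(x_e-M_e)}{s},
\]
and no other weight changes. So after round $t$ we have $\load_T(z)\le1-3\delta+W/s\le1-2\delta$, by~\eqref{eq:params}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemma~\ref{lem:loads} for vertex tests, at most $s$ edges at any vertex ever become late. Consider the rounds in which an edge $e$ is refused. If $e\in A$, its counter drops, and this happens at most $K-s$ times. If $e\notin A$, then $e$ meets an edge of $M'$; for late $e$ this holds because $M'$ is maximal. A late edge meeting $e$ is then colored, and this happens at most $rs$ times. By~\eqref{eq:params},
\[
\chiP(G)\le K+(r-1)s+1\le\big(1+(3r+5)\delta\big)\kappa\le(1+6r\delta)\kappa. \qedhere
\]
\end{proof}

\subsection{Bounding the Drift: Proof of Lemma~\ref{lem:steady}}\label{sec:drift}

The proof rests on the following statement, which we establish in Section~\ref{sec:oll}. Its bound does not depend on the size of the graph or on the number of steps.

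\begin{lemma}[Online Local Lemma]\label{lem:oll}
Let $\Gamma$ be a finite graph on a node set $I$, whose closed neighborhoods have at most $D\ge2$ nodes. In each step $t$, an adaptive adversary presents an \emph{anchor} $p_t\in I$, a probability space $\Omega_t$, and random variables $g_{t,v}\colon\Omega_t\to(0,2]$ for $v\in I$, such that
\[
\E[g_{t,v}]\le1\quad\text{for all }v,\qquad g_{t,v}\equiv1\quad\text{if }\dist_\Gamma(v,p_t)>1 .
\]
A player then picks an outcome $\omega_t\in\Omega_t$. The player has a deterministic strategy ensuring $\prod_{j\le t}g_{j,v}(\omega_j)\le D^{90}$ for all $v$ and $t$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:steady}]
Let $\Gamma$ be the graph on the tests in which two tests are adjacent if their roots are within distance $2\rho$. By (T1), we may take $D=(r\Delta)^{3\rho}$. Put $\theta=\delta/w$.

Consider a round with input $(x,a)$. Applying (T3) to $x/(1-2\delta)$ gives a $\rho$-local random matching $M\subseteq\mathrm{supp}(x)$ with
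\[
\Pr[e\in M]\ge\frac{1-\delta}{1-2\delta}\,x_e\ge\frac{x_e}{1-\delta}.
\]
For a test $T$, let $Z_T=\theta\,\load_T(aM)$. By (T2), $0\le Z_T\le\delta$, and so $e^{-Z_T}\le1-(1-\delta)Z_T$. It follows that $\E[e^{-Z_T}]\le1-\theta\,\load_T(ax)\le e^{-\theta\,\load_T(ax)}$. Therefore
\[
F_T:=\exp\big(\theta\,\load_T(a(x-M))\big)\quad\text{satisfies}\quad\E[F_T]\le1 .
\]

We fix the seeds of the vertices $v_1,\dots,v_n$ one at a time, each in one step of Lemma~\ref{lem:oll}. Let $F_T^{(i)}$ be the integral of $F_T$ over the seeds of $v_{i+1},\dots,v_n$. In the step for $v_i$, the anchor is the vertex test of $v_i$, the probability space is the seed space of $v_i$, and the random variable for $T$ is $F_T^{(i)}/F_T^{(i-1)}$, with the earlier seeds already fixed.

This variable has mean $1$. It lies in $(0,2]$, because any two values of $F_T$ differ by a factor of at most $e^\delta$. By (T1) and locality, $F_T$ depends only on seeds within distance $2\rho$ of the root of $T$. So the variable is identically $1$ unless $T$ is equal or adjacent to the anchor. The step is therefore legal. Once all seeds are fixed, we output the resulting matching.

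Within a round, the factors for $T$ multiply to $F_T/\E[F_T]\ge F_T$. We run a single instance of Lemma~\ref{lem:oll} across all rounds, and obtain
\[
\exp\Big(\theta\sum_{j\le t}\load_T\big(a^j(x^j-M^j)\big)\Big)\le D^{90}.
\]
Taking logarithms gives the bound $90\log D/\theta=W$.
\end{proof}

\subsection{Few Guards: Proof of Lemma~\ref{lem:oll}}\label{sec:oll}

Distances in this subsection refer to $\Gamma$. The ball $B(v,R)$ has at most $D^R$ nodes.

\subsubsection{Setup}

Let $R_i=5^i$ and $\tau_i=D^{50R_i}$ for $i\ge0$, and fix $i^*$ with $D^{4R_{i^*}}\ge|I|$. An \emph{$i$-spread set around $v$} is a set of ten nodes of $B(v,4R_i)$ whose pairwise distances exceed $2R_i$. There are at most $D^{40R_i}$ such sets.

The player maintains a growing collection of \emph{guards}. A guard of level $i<i^*$ has a center $u$, the \emph{territory} $B(u,3R_i)$ and the \emph{watch list} $B(u,4R_i)$. There is also one guard of level $i^*$, whose territory and watch list are $I$. Initially it is the only guard. Each step is assigned to a guard of lowest level whose territory contains the anchor, with ties broken by age. The \emph{level of the step} is the level of this guard.

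\begin{definition}[Potentials]
Let $\Phi_0(v)$ be the product of $g_{j,v}(\omega_j)$ over the steps so far. Suppose that $\Phi_i$ has been defined. The \emph{factor} $g^i_{t,v}$ is the ratio by which step $t$ multiplies $\Phi_i(v)$. For $i<i^*$, let $\Psi_i(v)$ be the product of these factors over the steps so far whose level is greater than $i$. Let $\Phi_{i+1}(v)$ be the average of
\[
\prod_{u\in U}\Psi_i(u)
\]
over the $i$-spread sets $U$ around $v$. If there is no such set, let $\Phi_{i+1}(v)=1$.
\end{definition}

All potentials start at $1$ and stay positive. The level of a step is determined before its outcome is chosen, so each factor $g^i_{t,v}$ is a known function on $\Omega_t$.

\begin{lemma}\label{lem:factors}
Each factor $g^i_{t,v}$ takes values in $(0,2]$ and has mean at most $1$. It is identically $1$ if $\dist(v,p_t)>R_i$, or if the level of step $t$ is less than $i$.
\end{lemma}
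\begin{proof}
For $i=0$ this is the hypothesis of Lemma~\ref{lem:oll}. Assume it for $i$, and consider $\Phi_{i+1}(v)$. A step of level at most $i$ changes no $\Psi_i(u)$, so its factor is $1$. Consider a step of higher level. An $i$-spread set has at most one node within distance $R_i$ of $p_t$. So each term of the average is multiplied either by $1$ or by a single factor $g^i_{t,u}$. Hence $g^{i+1}_{t,v}$ is a convex combination of such functions, with coefficients fixed before the step. If $\dist(v,p_t)>5R_i=R_{i+1}$, then no term changes.
\end{proof}

\subsubsection{The Strategy}

A guard $o$ of level $i$ keeps an \emph{account} $C_o(v)$ for each $v$ on its watch list. The account is the product of $g^i_{j,v}(\omega_j)$ over the steps $j$ assigned to $o$.

\begin{graybox}
\textbf{Algorithm 2: Guards.} In step $t$, assigned to a guard $o$ of level $i$:
\begin{enumerate}
\item Pick $\omega_t$ with $\sum_vC_o(v)\,g^i_{t,v}(\omega_t)\le\sum_vC_o(v)$, summing over the watch list of $o$.
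\item While there are $j<i^*$ and $u\in I$ such that $\Psi_j(u)\ge\tau_j$ and no guard of level $j$ has its center in $B(u,2R_j)$, create a guard of level $j$ with center $u$.
\end{enumerate}
\end{graybox}

A suitable $\omega_t$ exists by Lemma~\ref{lem:factors}, since the inequality holds in expectation. The sum of the accounts of $o$ starts at the size of its watch list and never increases. Thus
\begin{equation}\label{eq:account}
C_o(v)\le D^{4R_i}\qquad\text{at all times.}
\end{equation}

\begin{lemma}\label{lem:freeze}
For $i<i^*$, we always have $\Psi_i(v)\le2\tau_i$ for every node $v$, and $\Psi_i(u)\ge\tau_i$ for every center $u$ of a guard of level $i$.
\end{lemma}
\begin{proof}
Suppose a guard of level $i$ with center $u$ exists, and let $v\in B(u,2R_i)$. A step with $g^i_{t,v}\not\equiv1$ has its anchor in $B(v,R_i)\subseteq B(u,3R_i)$, so its level is at most $i$. Hence $\Psi_i(v)$ never changes again. Taking $v=u$ proves the second claim.

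Now suppose that $\Psi_i(v)$ changes in some step. By the above, no guard of level $i$ had its center in $B(v,2R_i)$ before this step. Since no guard was created at $v$, we had $\Psi_i(v)<\tau_i$. The step at most doubles this value.
\end{proof}

\subsubsection{Bounding the Potentials}

\begin{proof}[Proof of Lemma~\ref{lem:oll}]
Fix a time. We prove by downward induction on $i$ that $\Phi_i(v)\le D^{90R_i}$ for all $v$. The case $i=0$ is the lemma.

Only steps of level $i^*$ affect $\Phi_{i^*}$. So $\Phi_{i^*}(v)$ is an account of the top guard, and~\eqref{eq:account} gives the bound.

Let $i<i^*$. We claim that at most nine guards of level $i$ have their centers in $B(v,4R_i)$. Centers of level $i$ are at pairwise distances greater than $2R_i$, so ten of them would form an $i$-spread set around $v$. Lemma~\ref{lem:freeze} would then give
\[
\Phi_{i+1}(v)\ge\tau_i^{10}D^{-40R_i}=D^{460R_i}>D^{90R_{i+1}},
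\]
contrary to the induction hypothesis.

Now group the factors of $\Phi_i(v)$ by the level of the step. Steps of level below $i$ contribute $1$. Steps of level above $i$ contribute $\Psi_i(v)$. A guard of level $i$ centered outside $B(v,4R_i)$ contributes $1$, because the anchors of its steps are at distance greater than $R_i$ from $v$. Each remaining guard of level $i$ contributes its account for $v$. By Lemma~\ref{lem:freeze} and~\eqref{eq:account},
\[
\Phi_i(v)\le2\tau_i\,\big(D^{4R_i}\big)^9\le D^{90R_i}. \qedhere
\]
\end{proof}

\section{Painting Multigraphs}\label{sec:multi}

In this section $r=2$, and $\Delta$ is the maximum degree of $G$. We prove the following.

\begin{theorem}\label{thm:multi}
There is an absolute constant $C$ such that every loopless multigraph $G$ of maximum degree $\Delta\ge2$ satisfies
\[
\chiP(G)\le\chif(G)+C\,\Delta^{3/4}\log\Delta .
\]
\end{theorem}

Let $b$ be an integer with $30\le b\le\Delta/3$, to be chosen later. Besides the vertex tests, we use one test for each odd set $U$ such that $3\le|U|\le b$ and $G[U]$ is connected. It consists of the edges inside $U$, has capacity $(|U|-1)/2$, and is rooted at an arbitrary vertex of $U$.

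\begin{definition}[Parameters]
Let $N=2^h$ be the least power of two with $N\ge\Delta^2$. Let $B=hb$, $Q=\lceil B\log(2B)\rceil$ and $\rho=h(2Q+1)$.
\end{definition}

\begin{lemma}\label{lem:multisystem}
These tests form a $(5/b,\rho,1)$-system.
\end{lemma}

\subsection{The Algorithm}

To verify (T3), fix $x\ge0$ with all loads at most $1$. Let $H$ be the multigraph on $V$ with $\lceil(1-3/b)Nx_e\rceil$ \emph{copies} of each edge $e$ of $G$.

\begin{lemma}\label{lem:decompose}
The copies can be partitioned into $N$ matchings, some possibly empty.
\end{lemma}
\begin{proof}
Put $Y=(1-2/b)N$. Rounding up adds at most one copy per edge, and $|E_T|/c_T\le3\Delta/2\le N/b$ for every test. So $H$ has maximum degree at most $Y$, and $e_H(U)\le Y(|U|-1)/2$ for every tested set $U$.

Let $U$ be any odd set. If $|U|\le b$, then $G[U]$ has an odd component $U_0$, which is a single vertex or a tested set. Hence
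\[
e_H(U)\le Y\frac{|U_0|-1}2+Y\frac{|U\setminus U_0|}2=Y\frac{|U|-1}2 .
\]
If $|U|>b$, then $e_H(U)\le Y|U|/2\le(1+1/b)Y(|U|-1)/2$. By Fact~\ref{fact:edmonds}, $\chif(H)\le(1+1/b)Y\le(1-1/b)N$. Since $\sqrt N\ge3b$, Fact~\ref{fact:scheide} gives $\chi'(H)\le(1-1/b)N+3\sqrt N\le N$.
\end{proof}

Fix such a partition and an ordering of the copies. The union of two disjoint matchings consists of paths and even cycles, where two parallel copies count as a cycle. We halve the number of matchings $h$ times.

\begin{graybox}
\textbf{Algorithm 3: Local Rounding in Multigraphs.}\\
In each of $h$ phases, pair up the current matchings in a fixed way, and replace each pair $M_1,M_2$ by one matching as follows.
\begin{enumerate}
\item Delete each copy in $M_1\cup M_2$ independently with probability $1/B$.
\item Discard every component of the remainder that has more than $2Q$ copies.
\item In each other component, keep either its $M_1$-copies or its $M_2$-copies, according to a fair coin attached to the first copy of the component.
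\end{enumerate}
Output the set $M$ of edges of $G$ that have a copy in the final matching.
\end{graybox}

Every copy has its own deletion bit and coin for every phase. These are stored in the seed of one of its endpoints. Different components are vertex-disjoint, so each merge produces a matching. Edges with $x_e=0$ have no copies, so $M\subseteq\mathrm{supp}(x)$.

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:multisystem}]
A connected set of at most $b$ vertices is the vertex set of a walk of length $2b$ from its root, if the walk may pause. So each vertex is the root of at most $(\Delta+1)^{2b}\le(2\Delta)^\rho$ tests. The edges of a test lie within distance $b\le\rho$ of its root. This proves (T1). A matching has at most $(|U|-1)/2$ edges inside an odd set $U$, which proves (T2).

For (T3), condition on the history before some phase, and let $f$ be a copy that is still present. It is deleted with probability $1/B$. If its component is discarded, then on one of the two sides of $f$ the next $Q$ copies all escaped deletion. This has probability at most $2(1-1/B)^Q\le1/B$. Hence $f$ survives the phase with probability at least $(1-2/B)/2$. It survives all phases with probability at least $(1-2/B)^h/N\ge(1-2/b)/N$. At most one copy of an edge $e$ survives, so
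\[
\Pr[e\in M]\ge(1-3/b)Nx_e\cdot\frac{1-2/b}N\ge(1-5/b)x_e .
\]
Finally, the fate of $f$ in one phase is found by walking at most $2Q$ steps from $f$ in each direction. This inspects only copies whose endpoints are within distance $2Q+1$ of $f$. By induction on the phases, $M$ is $h(2Q+1)$-local.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Take $b=\lfloor c\,\Delta^{1/4}/\log\Delta\rfloor$ for a small absolute constant $c>0$. By Lemma~\ref{lem:greedy}, bounded values of $\Delta$ can be absorbed into $C$. So we may assume that $30\le b\le\Delta/3$.

We apply Theorem~\ref{thm:general} with $\delta=5/b$, $w=1$ and $\kappa=\chif(G)$. Fact~\ref{fact:edmonds} gives $\kappa\ge|E_T|/c_T$ for every test. Since $h=O(\log\Delta)$, we have $\rho=O(b\log^3\Delta)$. So the right-hand side of~\eqref{eq:kappa} is $O(b\log^4\Delta)$, while its left-hand side is at least $125\Delta/b^3$. Thus~\eqref{eq:kappa} holds if $c$ is small enough, and
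\[
\chiP(G)\le(1+60/b)\,\chif(G)=\chif(G)+O(\Delta^{3/4}\log\Delta). \qedhere
\]
\end{proof}

\section{Painting Hypergraphs}\label{sec:hyper}

We now return to general $r$.

\begin{theorem}\label{thm:hyper}
For every $r\ge2$ and $\eps>0$ there is $\eta_0>0$ with the following property. If all edges of $G$ have between $2$ and $r$ vertices, all degrees are at most $\Delta$, and the codegree is at most $\eta_0\Delta$, then $\chiP(G)\le(1+\eps)\Delta$.
\end{theorem}

Call $x\in\mathbb{R}_{\ge0}^E$ \emph{$\eta$-spread} if $d_v:=\sum_{e\ni v}x_e\le1$ for every vertex $v$, and $\sum_{e\supseteq\{u,v\}}x_e\le\eta$ for all distinct $u,v$. The rounding statement that we need is a local form of the well-known fact that such vectors are close to the matching polytope.

\begin{lemma}\label{lem:hyperround}
For every $r\ge2$ and $0<\delta\le1/6$ there are $\eta\in(0,1]$ and an integer $\rho\ge1$ such that every $\eta$-spread $x$ has a $\rho$-local random matching $M\subseteq\mathrm{supp}(x)$ with $\Pr[e\in M]\ge(1-\delta)x_e$ for all $e$.
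\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
We may assume that $\eps\le1$ and that $G$ has an edge. Let $\delta=\eps/(6r)$, and take $\eta,\rho$ from Lemma~\ref{lem:hyperround}. To the vertex tests, add one test for each pair of adjacent vertices. It consists of the edges containing both, has capacity $\eta$, and is rooted at one of the two. Each vertex is the root of at most $r\Delta$ tests, and loads at most $1$ mean exactly that $x$ is $\eta$-spread. So we have a $(\delta,\rho,1/\eta)$-system.

If $\eta_0\le\eta$, then $\kappa=\Delta$ bounds $|E_T|/c_T$ for every test. The codegree is at least $1$, so $\Delta\ge1/\eta_0$. Hence~\eqref{eq:kappa} holds when $\eta_0$ is small enough in terms of $r$ and $\eps$, and Theorem~\ref{thm:general} applies.
\end{proof}

\subsection{The Algorithm}

Let $\gamma=\delta/3$. For $t\in[0,1-\gamma]$, put
\[
q_v(t)=1-t\,d_v\in[\gamma,1],\qquad \lambda_e(t)=\frac{x_e}{\prod_{v\in e}q_v(t)}\le\gamma^{-r}x_e .
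\]
The intention is that $v$ is still unmatched at time $t$ with probability about $q_v(t)$. Choose $\rho\ge1$ so that $\gamma^{-r}(r\gamma^{-r})^\rho/\rho!\le\gamma$.

\begin{graybox}
\textbf{Algorithm 4: Local Rounding in Hypergraphs.}
\begin{enumerate}
\item For each edge $e\in\mathrm{supp}(x)$, sample an independent Poisson process of \emph{points} on $[0,1-\gamma]$ with intensity $\lambda_e(t)$. Order all points by time, breaking ties in a fixed way.
\item Scan the points in order. \emph{Accept} a point on $e$ if $e$ is disjoint from the edges of all points accepted earlier.
\item Call a point $p_0$ \emph{deep} if there are points $p_1,\dots,p_\rho$ such that each $p_i$ precedes $p_{i-1}$ and their edges intersect. Output the set $M$ of edges that have an accepted point which is not deep.
\end{enumerate}
\end{graybox}

The points of an edge are stored in the seed of one of its vertices. The output is always a matching in $\mathrm{supp}(x)$.

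\subsection{Analysis}

For $S\subseteq V$, let $\varphi(S,t)$ be the probability that no vertex of $S$ is covered by a point accepted before time $t$. Let
\[
\psi(S,t)=\frac{\varphi(S,t)}{\prod_{v\in S}q_v(t)}.
\]
For $k\ge1$, let $\beta^\eta_k(t)$ be the supremum of $|\psi(S,t)-1|$ over all hypergraphs with edge sizes in $[2,r]$, all $\eta$-spread $x$, and all $S$ with $|S|\le k$. This function is nondecreasing in $\eta$ and in $k$, and is at most $\gamma^{-k}$. It is measurable in $t$, being a supremum of continuous functions.

\begin{lemma}[Near-Independence Lemma]\label{lem:indep}
For all $k$ and $t$, we have $\beta^\eta_k(t)\to0$ as $\eta\to0$.
\end{lemma}

We prove this in Section~\ref{sec:indep}, and first deduce the rounding guarantee.

\begin{proof}[Proof of Lemma~\ref{lem:hyperround}]
By Lemma~\ref{lem:indep} and dominated convergence, we can choose $\eta\in(0,1]$ with $\int_0^{1-\gamma}\beta^\eta_r(t)\,dt\le\gamma$. The probability that $e$ has an accepted point is then
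\[
\int_0^{1-\gamma}\lambda_e(t)\varphi(e,t)\,dt=x_e\int_0^{1-\gamma}\psi(e,t)\,dt\ge(1-2\gamma)x_e .
\]
The edges meeting any given edge have total intensity at most $r\gamma^{-r}$. So the expected number of sequences $p_0,\dots,p_\rho$ as in Step~3, with $p_0$ on $e$, is at most $\gamma^{-r}x_e\,(r\gamma^{-r})^\rho/\rho!\le\gamma x_e$. Here the factorial accounts for the order of the times. Thus $\Pr[e\in M]\ge(1-3\gamma)x_e=(1-\delta)x_e$.

Whether a point on $e$ is deep depends only on the points of edges all of whose vertices are within distance $\rho$ of $e$. If it is not deep, then the recursion that decides its acceptance stays among these points. So $M$ is $\rho$-local.
\end{proof}

\subsection{Near-Independence: Proof of Lemma~\ref{lem:indep}}\label{sec:indep}

\begin{proof}
The set of uncovered vertices is a finite-state Markov chain with continuous rates. An uncovered set $S$ is first hit when a point falls on an uncovered edge $f$ that meets $S$. Therefore
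\[
\partial_t\varphi(S,t)=-\sum_{f\cap S\ne\emptyset}\lambda_f(t)\,\varphi(S\cup f,t).
\]
Using $q_v'=-d_v=-\sum_{f\ni v}x_f$, and omitting the argument $t$, we obtain
\[
\partial_t\psi(S)=\sum_{f\cap S\ne\emptyset}x_f\bigg(\psi(S)\sum_{v\in f\cap S}\frac1{q_v}-\frac{\psi(S\cup f)}{\prod_{v\in f\cap S}q_v}\bigg).
\]
Let $|S|\le k$. The edges with $|f\cap S|=1$ have total weight at most $k$, and for each of them the bracket has absolute value at most $2\beta^\eta_{k+r}/\gamma$. The edges with $|f\cap S|\ge2$ have total weight at most $k^2\eta$, and for each of them the bracket has absolute value at most $2r\gamma^{-k-2r}$. Integrating from $t_0$ to $t\ge t_0$ and taking suprema gives
\[
\beta^\eta_k(t)\le\beta^\eta_k(t_0)+\frac{2k}\gamma\int_{t_0}^t\beta^\eta_{k+r}(u)\,du+2rk^2\gamma^{-k-2r}\eta .
\]
Let $\beta_k=\lim_{\eta\to0}\beta_k^\eta$, which exists by monotonicity. By dominated convergence,
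\[
\beta_k(t)\le\beta_k(t_0)+\frac{2k}\gamma\int_{t_0}^t\beta_{k+r}(u)\,du .
\]

Suppose that $\beta_k(t_0)=0$ for all $k$, as is the case for $t_0=0$. Iterate the last inequality $j$ times, and use $\beta_{k+jr}\le\gamma^{-k-jr}$. Since $\prod_{i<j}(k+ir)/j!\le r^j\binom{k+j-1}{j}\le r^j2^{k+j}$, we get
\[
\beta_k(t)\le\Big(\frac{2(t-t_0)}\gamma\Big)^j\,\frac{\prod_{i<j}(k+ir)}{j!}\,\gamma^{-k-jr}\le\Big(\frac2\gamma\Big)^k\Big(\frac{4r(t-t_0)}{\gamma^{r+1}}\Big)^j .
\]
If $t-t_0\le\gamma^{r+1}/(8r)$, this tends to $0$ as $j\to\infty$. So all the functions $\beta_k$ vanish on a further interval whose length depends only on $r$ and $\gamma$. Finitely many such intervals cover $[0,1-\gamma]$.
\end{proof}

\begin{thebibliography}{BSVW25}\small

\bibitem[AFK02]{AFK02} S.~Arora, A.~Frieze and H.~Kaplan. A new rounding procedure for the assignment problem with applications to dense graph arrangement problems. \emph{Math. Program.} 92, 2002.

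\bibitem[Bec91]{Bec91} J.~Beck. An algorithmic approach to the Lov\'asz local lemma I. \emph{Random Structures Algorithms} 2, 1991.

\bibitem[Bec08]{Bec08} J.~Beck. \emph{Combinatorial Games: Tic-Tac-Toe Theory}. Cambridge University Press, 2008.

\bibitem[BKW97]{BKW97} O.~V. Borodin, A.~V. Kostochka and D.~R. Woodall. List edge and list total colourings of multigraphs. \emph{J. Combin. Theory Ser. B} 71, 1997.

\bibitem[BMN92]{BMN92} A.~Bar-Noy, R.~Motwani and J.~Naor. The greedy algorithm is optimal for on-line edge coloring. \emph{Inform. Process. Lett.} 44, 1992.

\bibitem[BMV26]{BMV26} J.~Blikstad, Y.~Maus and T.~de Vos. Deterministic edge coloring with few colors in CONGEST. arXiv:2603.02689, 2026.

\bibitem[BSVW24]{BSVW24} J.~Blikstad, O.~Svensson, R.~Vintan and D.~Wajc. Online edge coloring is (nearly) as easy as offline. \emph{STOC}, 2024.

\bibitem[BSVW25]{BSVW25} J.~Blikstad, O.~Svensson, R.~Vintan and D.~Wajc. Online edge coloring: Sharp thresholds. arXiv:2507.21560, 2025.

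\bibitem[CJZ19]{CJZ19} G.~Chen, G.~Jing and W.~Zang. Proof of the Goldberg--Seymour conjecture on edge-colorings of multigraphs. arXiv:1901.10316, 2019.

\bibitem[CP19]{CP19} Y.-J. Chang and S.~Pettie. A time hierarchy theorem for the LOCAL model. \emph{SIAM J. Comput.} 48, 2019.

\bibitem[CVZ11]{CVZ11} C.~Chekuri, J.~Vondr\'ak and R.~Zenklusen. Multi-budgeted matchings and matroid intersection via dependent rounding. \emph{SODA}, 2011.

\bibitem[DGK16]{DGK16} L.~Duraj, G.~Gutowski and J.~Kozik. Chip games and paintability. \emph{Electron. J. Combin.} 23, 2016.

\bibitem[Edm65]{Edm65} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. \emph{J. Res. Nat. Bur. Standards} 69B, 1965.

\bibitem[ES73]{ES73} P.~Erd\H{o}s and J.~L. Selfridge. On a combinatorial game. \emph{J. Combin. Theory Ser. A} 14, 1973.

\bibitem[FG17]{FG17} M.~Fischer and M.~Ghaffari. Sublogarithmic distributed algorithms for Lov\'asz local lemma, and the complexity hierarchy. \emph{DISC}, 2017.

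\bibitem[Gal95]{Gal95} F.~Galvin. The list chromatic index of a bipartite multigraph. \emph{J. Combin. Theory Ser. B} 63, 1995.

\bibitem[Gut11]{Gut11} G.~Gutowski. Mr.~Paint and Mrs.~Corrector go fractional. \emph{Electron. J. Combin.} 18, 2011.

\bibitem[HJ97]{HJ97} R.~H\"aggkvist and J.~Janssen. New bounds on the list-chromatic index of the complete graph and other simple graphs. \emph{Combin. Probab. Comput.} 6, 1997.

\bibitem[Kah96]{Kah96} J.~Kahn. Asymptotically good list-colorings. \emph{J. Combin. Theory Ser. A} 73, 1996.

\bibitem[Kah00]{Kah00} J.~Kahn. Asymptotics of the list-chromatic index for multigraphs. \emph{Random Structures Algorithms} 17, 2000.

\bibitem[MR00]{MR00} M.~Molloy and B.~Reed. Near-optimal list colorings. \emph{Random Structures Algorithms} 17, 2000.

\bibitem[NO08]{NO08} H.~N. Nguyen and K.~Onak. Constant-time approximation algorithms via local improvements. \emph{FOCS}, 2008.

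\bibitem[Peg11]{Peg11} W.~Pegden. Highly nonrepetitive sequences: Winning strategies from the local lemma. \emph{Random Structures Algorithms} 38, 2011.

\bibitem[Sch09]{Sch09} U.~Schauz. Mr.~Paint and Mrs.~Correct. \emph{Electron. J. Combin.} 16, 2009.

\bibitem[Sch10]{Sch10} U.~Schauz. Flexible color lists in Alon and Tarsi's theorem, and time scheduling with unreliable participants. \emph{Electron. J. Combin.} 17, 2010.

\bibitem[Sche10]{Sche10} D.~Scheide. Graph edge colouring: Tashkinov trees and Goldberg's conjecture. \emph{J. Combin. Theory Ser. B} 100, 2010.

\bibitem[Spe95]{Spe95} J.~Spencer. Asymptotic packing via a branching process. \emph{Random Structures Algorithms} 7, 1995.

\bibitem[Zhu09]{Zhu09} X.~Zhu. On-line list colouring of graphs. \emph{Electron. J. Combin.} 16, 2009.

\end{thebibliography}

\end{document}
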